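# A subnormal operator without nontrivial hyperinvariant subspaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a pure subnormal operator whose commutant is transitive. This answers the hyperinvariant subspace problem for subnormal operators, and hence for hyponormal operators, in the negative. The operator is multiplication by $z$ on a direct integral of mean closures of rational functions. We also settle the problem for every exponent $1\le t<\infty$: all nonscalar restrictions of multiplication operators on $L^t$-spaces have nontrivial hyperinvariant subspaces if and only if $t>2$.

## 1. Introduction

An operator on a complex Hilbert space is *subnormal* if it is the restriction of a normal operator to an invariant subspace. It is *pure* if it has no normal direct summand. A closed subspace is *hyperinvariant* for $S$ if it is invariant under every bounded operator commuting with $S$. A long-standing question is:

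> Does every nonscalar subnormal operator have a nontrivial hyperinvariant subspace?

### Previous results

Brown [3] proved that subnormal operators have invariant subspaces, and Olin and Thomson [10] proved that they are reflexive.

Much of the theory concerns the spaces $P^t(\mu)$ and $R^t(K,\mu)$. These are the closures in $L^t(\mu)$ of the polynomials and of the rational functions with poles off $K$. Their point evaluations, boundary values and invariant subspaces were studied by Thomson [13], Aleman, Richter and Sundberg [1], Yang [14], and Conway and Yang [5]. The exponent $2$ is critical. For $t>2$, Brennan's Cauchy transform argument [2] produces bounded point evaluations. For $t=2$, Fernström [6] showed that there may be none.

The question above has a positive answer in several cases:

- for rationally cyclic subnormal operators, that is, for multiplication by $z$ on $R^2(K,\mu)$ (Thomson [12]);
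- for the classes treated by Foias, Jung, Ko and Pearcy [7];
- for subnormal contractions whose powers do not tend strongly to zero (Gamal' [8]).

The general case is recorded as open in [8].

For arbitrary Hilbert space operators, OpenAI [11] recently constructed a quasinilpotent counterexample, and Müller and Tomilov [9] simplified it. A counterexample to the invariant subspace problem has also been announced [4]. None of these operators is subnormal: a quasinilpotent subnormal operator is zero, and subnormal operators have invariant subspaces.

### New results

**Theorem A.** *There is a pure subnormal operator $S$ on a separable Hilbert space $H$, with spectrum the closed unit disc, that has no hyperinvariant subspace other than $\{0\}$ and $H$.*

*More strongly, the operators that commute with the minimal normal extension of $S$ and leave $H$ invariant have no common nontrivial closed invariant subspace in $H$.*

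*The closure of every bounded plane domain is also the spectrum of a pure subnormal operator without nontrivial hyperinvariant subspaces.*

Call an operator *$t$-subnormal* if it is the restriction to a closed invariant subspace of multiplication by a bounded function on $L^t(m)$, where $m$ is $\sigma$-finite.

**Theorem B.** *Let $1\le t<\infty$. Every nonscalar $t$-subnormal operator has a nontrivial hyperinvariant subspace if and only if $t>2$.*

The positive half of Theorem B is Brennan's argument, which we include in Section 6. The new half is the counterexample for each $t\le2$.

### Method

From [11] we take the idea of forming a direct integral over a probability space, with intertwiners that move between fibres along a measure-preserving map. That map increases all but finitely many members of a sequence of cyclic counters.

In [11] and [9] the fibres are weighted shifts whose invariant subspaces form a chain. This is impossible for subnormal fibres, and we do not classify their invariant subspaces. Instead we build spaces $X^x\subset L^t(\mu_x)$, indexed by sequences of counters $x=(x_j)$, with the following division property:

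> If $y_j=x_j+1$ for all large $j$, then the rational multipliers from $X^x$ to $X^y$ carry every nonzero $f\in X^x$ onto a dense subset of $X^y$.

The spaces are obtained from a weighted Bergman space by adjoining finer and finer lattices of poles. A large weight near the new poles makes their contribution small. A sufficiently fine lattice nevertheless permits approximate division by every function in a prescribed compact family. The reason is that points have zero $W^{1,2}$-capacity, which is also the phenomenon behind Fernström's example.

The proofs use only standard complex analysis, functional analysis and measure theory.

### Notation

In Sections 2–5 we fix $1\le t\le2$. Let $\mathbb D$ be the unit disc, $dA$ area measure, and $d(z)=1-|z|$. For a weight $W\ge0$ put
$$\|f\|_W=\|fW\|_{L^t}=\Big(\int_{\mathbb D}|fW|^t\,dA\Big)^{1/t}.$$
Note that the weight multiplies the function before the power is taken. Let
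$$\mathcal A=\{h\text{ holomorphic in }\mathbb D:\ \|h\|_d<\infty\}.$$
This is a Banach space whose bounded sets are locally uniformly bounded. The polynomials are dense in it, since the weight is radial and so Fejér means converge.

We write $\|\cdot\|_\infty$ for the supremum on $\mathbb D$. The letter $C$ denotes absolute constants.

## 2. One lattice of poles

For $0<\delta\le1/4$ put
$$Z_\delta=\{a\in\delta(\mathbb Z+i\mathbb Z):|a|\le1-2\delta\},\qquad q_\delta(z)=\prod_{a\in Z_\delta}(z-a).$$
For $a\in Z_\delta$, let $I_a$ be the half-open lattice square of side $\delta$ centred at $a$, and let $\Delta_a$ be the disc of radius $\delta^3$ centred at $a$. Put $\Delta=\bigcup_a\Delta_a$.

The squares are disjoint and lie in $\mathbb D$, so there are at most $\pi\delta^{-2}$ of them. On $I_a$ we have $d(a)/2\le d\le2d(a)$. Also
$$|z-a|\ge\delta/2\quad\text{and}\quad|z-\zeta|\le3|z-a|\qquad(z\notin I_a,\ \zeta\in I_a).\tag{2.1}$$

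For $\kappa\ge1$ define weights $v=v_{\delta,\kappa}$ and $\hat v=\hat v_{\delta,\kappa}$. Both equal $1$ off $\Delta$, and
$$v(z)=\kappa\,\delta^{-2-4/t}|z-a|,\qquad\hat v(z)=\kappa\,\delta^{1-4/t}\qquad(z\in\Delta_a).$$
Then $v\le\hat v$ and $\hat v\ge1$. On $\mathbb D\setminus Z_\delta$, the quotient $v/|q_\delta|$ is bounded above and below by positive constants depending on $\delta$ and $\kappa$.

Direct computation gives
$$\int_{\Delta_a}\hat v^t\,dA=\pi\delta^2(\kappa\delta)^t,\qquad
\int_{\Delta_a}\Big(\frac{\delta^2v}{|z-a|}\Big)^tdA=\pi\delta^2\kappa^t.\tag{2.2}$$
Integration in polar coordinates for the exponent $2$, followed by Hölder's inequality, gives
$$\int_{I_a\setminus\Delta_a}\Big(\frac{\delta^2}{|z-a|}\Big)^tdA\le\delta^2\big(4\pi\delta^2\log(1/\delta)\big)^{t/2}.\tag{2.3}$$
For $h\in\mathcal A$, the submean inequality on discs of radius $\delta/4$ gives
$$\sup_{\Delta_a}|hd|^t\le C\delta^{-2}\int_{I_a}|hd|^t\,dA.\tag{2.4}$$
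Combining (2.4) with (2.2) and summing over $a$, we obtain
$$\|h1_\Delta\|_{d\hat v}\le C\kappa\delta\,\|h\|_d\qquad(h\in\mathcal A).\tag{2.5}$$

### Removing the poles

**Lemma 1.** *There is a linear projection $P_\delta$ of $q_\delta^{-1}\mathcal A$ onto $\mathcal A$ such that, for all $f\in q_\delta^{-1}\mathcal A$ and $\kappa,\kappa'\ge1$,*
$$\|(f-P_\delta f)1_{\mathbb D\setminus\Delta}\|_d\le\frac C\kappa\|f\|_{dv_{\delta,\kappa}},\qquad
\|f-P_\delta f\|_{dv_{\delta,\kappa'}}\le\frac{C\kappa'}\kappa\|f\|_{dv_{\delta,\kappa}}.$$

*Proof.* Write the residue of $f$ at $a$ as $\delta^2c_a$. Put
$$b=\sum_a|c_a|\,d(a)1_{I_a},\qquad\beta=\|b\|_{L^t}.$$
The submean inequality for the holomorphic function $(z-a)f$ on $\Delta_a$ gives
$$\int_{\Delta_a}|f\,d\,v_{\delta,\kappa}|^t\,dA\ge\pi(\kappa/2)^t\,\delta^2|c_a|^td(a)^t.$$
Summing over $a$,
$$\beta\le2\kappa^{-1}\|f\|_{dv_{\delta,\kappa}}.\tag{2.6}$$

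Choose $a^*\in\partial\mathbb D$ with $|a-a^*|=d(a)$, and define
$$R(z)=\delta^2\sum_ac_a\frac{a-a^*}{(z-a)(z-a^*)},\qquad P_\delta f=f-R.$$
Since $|z-a^*|\ge d(z)$,
$$d(z)|R(z)|\le\sum_a\frac{\delta^2|c_a|d(a)}{|z-a|}=U(z)+V(z).$$
Here $U$ is the sum of the terms with $z\notin I_a$, and $V$ is the remaining term, if there is one. In particular $d\cdot R$ is bounded near $\partial\mathbb D$. As $R$ has the same principal parts as $f$ in $\mathbb D$, the map $P_\delta$ is a projection onto $\mathcal A$.

By (2.1),
$$U(z)\le3\int_{\mathbb D}\frac{b(\zeta)}{|z-\zeta|}\,dA(\zeta),\qquad U(z)\le\frac2\delta\int_{\mathbb D}b\,dA\le\frac{C\beta}\delta.$$
The first bound and Young's convolution inequality give $\|U\|_{L^t}\le C\beta$. By (2.3), $\|V1_{\mathbb D\setminus\Delta}\|_{L^t}\le C\beta$. Hence
$$\|R1_{\mathbb D\setminus\Delta}\|_d\le C\beta.$$
On $\Delta$, use the second bound for $U$ with the first identity in (2.2), and use the second identity in (2.2) for $V$. This gives
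$$\|R1_\Delta\|_{dv_{\delta,\kappa'}}\le C\kappa'\beta.$$
Both assertions now follow from (2.6). ∎

### Approximate division

We first divide using smooth multipliers. This is the essential use of $t\le2$.

**Lemma 2.** *Let $0\ne f\in\mathcal A$ and let $h$ be a polynomial. Then*
$$\inf_{\varphi\in C_c^\infty(\mathbb D)}\big(\|\varphi f-h\|_d+\|f\,\bar\partial\varphi\|_d\big)=0.$$

*Proof.* Suppose $\chi\in C_c^\infty(\mathbb D)$ vanishes near each zero of $f$. Then $\varphi=\chi h/f$ belongs to $C_c^\infty(\mathbb D)$, and
$$\varphi f-h=(\chi-1)h,\qquad f\,\bar\partial\varphi=h\,\bar\partial\chi.$$
Since $h$ is bounded, it suffices to make $\|1-\chi\|_d+\|\nabla\chi\|_d$ small.

Choose a smooth $\chi_0$ with values in $[0,1]$ that equals $0$ where $d\le s$, equals $1$ where $d\ge2s$, and satisfies $|\nabla\chi_0|\le2/s$. The functions $1-\chi_0$ and $d\,|\nabla\chi_0|$ are bounded by $4$ and vanish off a set of area at most $4\pi s$. Thus $\|1-\chi_0\|_d+\|\nabla\chi_0\|_d\to0$ as $s\to0$.

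Fix $s$, and let $\lambda_1,\dots,\lambda_k$ be the zeros of $f$ in the support of $\chi_0$. Take a smooth $\theta:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For $0<\rho<1$ put
$$\theta_l(z)=\theta\Big(\frac{\log|z-\lambda_l|}{\log\rho}\Big),\qquad\chi=\chi_0\prod_{l=1}^k\theta_l.$$
The function $\theta_l$ is $0$ for $|z-\lambda_l|\le\rho^2$ and $1$ for $|z-\lambda_l|\ge\rho$. Moreover $\int|\nabla\theta_l|^2dA=O(1/\log(1/\rho))$. Hence, as $\rho\to0$, we have $\chi\to\chi_0$ and $\nabla\chi\to\nabla\chi_0$ in $L^2(\mathbb D)$, and therefore in $L^t(\mathbb D)$. ∎

Next we replace a smooth multiplier by a rational one.

**Lemma 3.** *Fix $\kappa\ge1$ and $\varphi\in C_c^\infty(\mathbb D)$. Put $\psi=\bar\partial\varphi/\pi$ and*
$$r_\delta(z)=\sum_{a\in Z_\delta}\frac{\delta^2\psi(a)}{z-a}.$$
*There are numbers $\eta(\delta)\to0$, depending on $\kappa$ and $\varphi$, such that for small $\delta$ and all $f,h\in\mathcal A$,*
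$$\|r_\delta f-h\|_{dv_{\delta,\kappa}}\le\|\varphi f-h\|_d+C\kappa\|f\,\bar\partial\varphi\|_d+\eta(\delta)\big(\|f\|_d+\|h\|_d\big).$$

*Proof.* The step functions $\psi_\delta=\sum_a\psi(a)1_{I_a}$ converge uniformly to $\psi$. Write $r_\delta=r_1+r_2$, where $r_2=\delta^2\psi(a)/(z-a)$ on $I_a$ and $r_2=0$ off the squares.

We claim that $r_1\to\varphi$ uniformly on $\mathbb D$. For $\zeta\in I_a$, $z\notin I_a$, (2.1) gives
$$\Big|\frac1{z-a}-\frac1{z-\zeta}\Big|\le\frac1{|z-\zeta|}\min\Big(2,\frac{3\delta}{|z-\zeta|}\Big).$$
If $z,\zeta\in I_a$, the same right side bounds $1/|z-\zeta|$. Integrating in $\zeta$, we get
$$\sup_{z\in\mathbb D}\Big|r_1(z)-\int_{\mathbb D}\frac{\psi_\delta(\zeta)}{z-\zeta}\,dA(\zeta)\Big|\le C\|\psi\|_\infty\,\delta\log(1/\delta).$$
The claim follows from the Cauchy–Pompeiu formula $\varphi(z)=\int\psi(\zeta)(z-\zeta)^{-1}dA(\zeta)$.

Below, all $o(1)$ terms are independent of $f$ and $h$.

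*Off $\Delta$* we have $v=1$ and
$$r_\delta f-h=(\varphi f-h)+(r_1-\varphi)f+r_2f.$$
The middle term has norm $o(1)\|f\|_d$. For small $\delta$, the function $r_2$ is supported in a fixed compact subset of $\mathbb D$, on which $|f|\le C_\varphi\|f\|_d$. So (2.3) gives $\|r_2f1_{\mathbb D\setminus\Delta}\|_d=o(1)\|f\|_d$.

*On $\Delta$* write $r_\delta f-h=(r_1f-h)+r_2f$. Since $r_1$ is bounded independently of $\delta$, (2.5) gives
$$\|(r_1f-h)1_\Delta\|_{dv}=o(1)(\|f\|_d+\|h\|_d).$$
By (2.2) and (2.4),
$$\|r_2f1_\Delta\|_{dv}^t\le\pi\delta^2\kappa^t\sum_a|\psi(a)|^t\sup_{\Delta_a}|fd|^t\le C\kappa^t\|\psi_\delta f\|_d^t.$$
Finally, $\|\psi_\delta f\|_d\le\|\psi f\|_d+o(1)\|f\|_d$. Adding these estimates proves the lemma. ∎

**Proposition 4.** *Let $\kappa,B\ge1$ and $\varepsilon>0$. Let $E\subset\mathbb D$ be compact, let $\mathcal H$ be a finite set of polynomials, and put*
$$\mathcal F(B,E)=\{f\in\mathcal A:\ \|f\|_d\le B,\ \|f1_E\|_d\ge1/B\}.$$
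*For every sufficiently small $\delta$ there is a finite set $\mathcal P$ of polynomials with the following property. For each $f\in\mathcal F(B,E)$ and $h\in\mathcal H$, some $p\in\mathcal P$ satisfies*
$$\Big\|\frac p{q_\delta}f-h\Big\|_{dv_{\delta,\kappa}}<\varepsilon.$$

*Proof.* By Montel's theorem and Fatou's lemma, $\mathcal F(B,E)$ is compact for locally uniform convergence. It does not contain $0$.

Fix $h\in\mathcal H$, and let $C$ be the constant of Lemma 3. For each $\varphi\in C_c^\infty(\mathbb D)$, the condition
$$\|\varphi f-h\|_d+C\kappa\|f\,\bar\partial\varphi\|_d<\varepsilon/2$$
defines an open subset of $\mathcal F(B,E)$, because $\varphi$ has compact support. By Lemma 2 these sets cover $\mathcal F(B,E)$, so finitely many of them do.

Doing this for each $h$ produces finitely many functions $\varphi$, chosen independently of $\delta$. Apply Lemma 3 to each of them. For small $\delta$ all the error terms are less than $\varepsilon/2$, and each $r_\delta$ has the form $p/q_\delta$. ∎

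The order of choices matters. We may first take $\kappa$ as large as we like, making the errors in Lemma 1 small, and then obtain Proposition 4 by decreasing $\delta$.

## 3. The spaces $X^x$

Let
$$\Omega=\prod_{j\ge1}\{0,1,\dots,2^j-1\}.$$
Enumerate the pairs $(j,i)$ with $j\ge1$ and $1\le i\le2^j-1$ in lexicographic order. Call the $n$th pair $(j(n),i(n))$ *stage $n$*. Stage $n=(j,i)$ is *active* for $x\in\Omega$ if $x_j\ge i$.

At stage $n=(j,i)$ we shall choose numbers $\varepsilon_n>0$, $\Lambda_n\ge1$, $\delta_n>0$ and a finite set $\mathcal P_n$ of polynomials. None of them depends on $x$. Put $\kappa_n=\Lambda_n^{2^j-i}$, and define
$$(q_n^x,\ v_n^x)=\begin{cases}\big(q_{\delta_n},\ v_{\delta_n,\kappa}\big)\ \text{ with }\kappa=\Lambda_n^{2^j-x_j},&\text{if }n\text{ is active for }x,\\[2pt]\big(1,\ \hat v_{\delta_n,\kappa_n}\big),&\text{otherwise.}\end{cases}$$
In the active case $\Lambda_n\le\kappa\le\kappa_n$. Thus $v_n^x\le\hat v_{\delta_n,\kappa_n}$ always, and $v_n^x$ is a pointwise nonincreasing function of $x_j$.

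For $n\ge0$ set
$$Q_n^x=\prod_{k=1}^nq_k^x,\qquad w_n^x=d\prod_{k=1}^nv_k^x,\qquad W_n^x=\frac{w_n^x}{|Q_n^x|},\qquad X_n^x=\frac1{Q_n^x}\mathcal A.$$
The spaces $X_n^x$ increase with $n$. Poles from different stages are allowed to coincide. Write $\|f\|_{n,x}=\|fw_n^x\|_{L^t}$, so that for $n\ge1$
$$\|f\|_{n,x}=\|Q_n^xf\|_{W_n^x}=\|Q_{n-1}^xf\|_{W_{n-1}^xv_n^x}.\tag{3.1}$$

Once stages $1,\dots,n$ have been chosen, there are only finitely many distinct weights $W_n^x$, each comparable to $d$. So we can fix $L_n\ge1$ such that
$$L_n^{-1}d\le W_n^x\le L_nd\ \text{ a.e. for all }x,\qquad\prod_{k=1}^n\max(1,\|q_{\delta_k}\|_\infty)\le L_n.\tag{3.2}$$
In particular, $X_n^x$ is complete in the norm $\|\cdot\|_{n,x}$. The functions $z^l/Q_n^x$, $l\ge0$, span a dense subspace of it.

### Choice of parameters

Let $C_0\ge1$ be a constant valid in both (2.5) and Lemma 1. Start with $\varepsilon_0=1/2$, $\mathcal P_0=\varnothing$ and $L_0=1$. At stage $n$ write $L=L_{n-1}$, and make the following choices in order.

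1. Choose $0<\varepsilon_n\le\varepsilon_{n-1}/2$ such that $\varepsilon_n\|p\|_\infty\le1/n$ for all $p\in\mathcal P_{n-1}$.

2. Put $\Lambda_n=4C_0L^3/\varepsilon_n$. This determines $\kappa_n$.

3. Choose $\delta_n\le4^{-n}$ so small that $C_0L^2\kappa_n\delta_n\le\varepsilon_n/4$ and that Proposition 4 applies with
$$\kappa=\kappa_n,\qquad\varepsilon=\varepsilon_n/L,\qquad B=4L,\qquad E=E_n=\{|z|\le n/(n+1)\}$$
and the finite set of polynomials
$$\mathcal H_n=\{z^l\,Q_{n-1}^x/Q_k^x:\ x\in\Omega,\ 0\le k,l<n\}.$$
Let $\mathcal P_n$ be the set supplied by that proposition.

Note that $\sum_{n\ge1}\varepsilon_n\le1/2$ and $\sum_{k>n}\varepsilon_k\le2\varepsilon_{n+1}$.

Define a projection $\pi_n^x$ of $X_n^x$ onto $X_{n-1}^x$ as follows. It is the identity if $n$ is inactive for $x$. If $n$ is active, put
$$\pi_n^xf=P_{\delta_n}(Q_{n-1}^xf)/Q_{n-1}^x.$$

**Lemma 5.** *Let $n=(j,i)$ and $x,y\in\Omega$.*

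(a) *If $f\in X_{n-1}^x$, then $\|f(w_n^x-w_{n-1}^x)\|_{L^t}\le\varepsilon_n\|f\|_{n-1,x}$.*

(b) *If $f\in X_n^x$, then $\|\pi_n^xf\|_{n-1,x}\le(1+\varepsilon_n)\|f\|_{n,x}$.*

(c) *If $f\in X_n^x$ and $y_j=x_j+1$, then*
$$\|Q_{n-1}^x(f-\pi_n^xf)\|_{dv_n^y}\le\varepsilon_nL_{n-1}^{-2}\|f\|_{n,x}.$$

*Proof.* Write $L=L_{n-1}$, $W=W_{n-1}^x$, $v=v_n^x$ and $\hat v=\hat v_{\delta_n,\kappa_n}$. Let $\Delta$ be the union of the discs of stage $n$. By (2.5), (3.2) and choice 3,
$$\|h1_\Delta\|_{W\hat v}\le(\varepsilon_n/4)\|h\|_W\qquad(h\in\mathcal A).\tag{3.3}$$
Since $|v-1|\le\hat v1_\Delta$, taking $h=Q_{n-1}^xf$ proves (a).

If $n$ is inactive for $x$, then (b) holds because $v\ge1$, and the left side of (c) is zero. So suppose $n$ is active. Put $g=Q_{n-1}^xf$ and $h=P_{\delta_n}g$. Here $v=v_{\delta_n,\kappa}$ with $\kappa\ge\Lambda_n$. Lemma 1 and (3.3) give
$$\begin{aligned}\|h\|_W&\le\|g1_{\mathbb D\setminus\Delta}\|_W+\|(g-h)1_{\mathbb D\setminus\Delta}\|_W+\|h1_\Delta\|_W\\&\le(1+C_0L^2/\Lambda_n)\|g\|_{Wv}+(\varepsilon_n/4)\|h\|_W.\end{aligned}$$
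Now $C_0L^2/\Lambda_n\le\varepsilon_n/4$ and $(1+\varepsilon_n/4)/(1-\varepsilon_n/4)\le1+\varepsilon_n$. By (3.1), this proves (b).

In (c) we have $v_n^y=v_{\delta_n,\kappa/\Lambda_n}$. Lemma 1 gives
$$\|g-h\|_{dv_n^y}\le\frac{C_0}{\Lambda_n}\|g\|_{dv}\le\frac{C_0L}{\Lambda_n}\|f\|_{n,x}\le\frac{\varepsilon_n}{L^2}\|f\|_{n,x}.\qquad∎$$

### Passing to the limit

The discs of stage $n$ have total area at most $\pi^2\delta_n^4$. So almost every $z$ lies in the discs of only finitely many stages and is not a lattice point of any stage. For such $z$, the sequence $w_n^x(z)$ is positive and eventually constant, for every $x$. Call its limit $w^x(z)$, and set $w^x=1$ on the exceptional null set. The function $(x,z)\mapsto w^x(z)$ is Borel. Put
$$d\mu_x=(w^x)^t\,dA,\qquad\|f\|_x=\|f\|_{L^t(\mu_x)}.$$

Let $f\in X_n^x$. We have $\prod(1+\varepsilon_k)\le2$ and $\prod(1-\varepsilon_k)\ge1/2$, with the products over $k\ge1$. So Lemma 5(a) shows that $\|f\|_{k,x}$ lies between $\frac12\|f\|_{n,x}$ and $2\|f\|_{n,x}$ for all $k\ge n$. It then shows that $(fw_k^x)_k$ is Cauchy in $L^t$. The limit is $fw^x$, and therefore
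$$\tfrac12\|f\|_{n,x}\le\|f\|_x\le2\|f\|_{n,x},\qquad\|f(w^x-w_n^x)\|_{L^t}\le4\varepsilon_{n+1}\|f\|_{n,x}.\tag{3.4}$$
Taking $n=0$ and $f=1$ shows that the measures $\mu_x$ have uniformly bounded mass.

Define
$$X^x=\text{the closure of }\bigcup_nX_n^x\text{ in }L^t(\mu_x).$$
By (3.4), this is the closed span of the rational functions $z^l/Q_k^x$, $k,l\ge0$. It is invariant under multiplication by $H^\infty(\mathbb D)$.

For $f\in X_k^x$ with $k\ge n$, put $\Pi_n^xf=\pi_{n+1}^x\cdots\pi_k^xf$. This does not depend on $k$. By Lemma 5(b) and (3.4),
$$\|\Pi_n^xf\|_{n,x}\le4\|f\|_x.\tag{3.5}$$
Thus $\Pi_n^x$ extends to a bounded projection of $X^x$ onto $X_n^x$. The extension satisfies (3.5) and $\Pi_{n-1}^x=\pi_n^x\Pi_n^x$.

These projections have norm at most $8$ on $X^x$, so $\Pi_n^xf\to f$ for every $f\in X^x$. With the second estimate in (3.4), this gives
$$(\Pi_n^xf)\,w_n^x\longrightarrow fw^x\quad\text{in }L^t(\mathbb D,dA).\tag{3.6}$$

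## 4. The division theorem

Say that *$y$ follows $x$ after stage $N$* if $y_{j(n)}=x_{j(n)}+1$, as integers, for every $n>N$.

**Lemma 6.** *Suppose $y$ follows $x$ after stage $N$. Let $p$ be a polynomial, and put*
$$r=p\,Q_N^x/Q_N^y.\tag{4.1}$$
*Then:*

(a) *$|r|w^y\le L_N^2\|p\|_\infty w^x$ almost everywhere.*

(b) *$rX_n^x\subset X_n^y$ for all $n\ge N$, and $rX^x\subset X^y$.*

(c) *$\|r(f-\Pi_N^xf)\|_y\le16\,\varepsilon_{N+1}\|p\|_\infty\|f\|_x$ for all $f\in X^x$.*

*Proof.* (a) By (3.2),
$$|r|w_N^y=|p|\,|Q_N^x|\,W_N^y\le L_N^2\|p\|_\infty w_N^x.$$
For $n>N$ we have $v_n^y\le v_n^x$. Multiplying these inequalities gives (a).

(b) Every stage after $N$ that is active for $x$ is active for $y$. So for $n\ge N$,
$$s_n:=r\,\frac{Q_n^y}{Q_n^x}=p\prod_{N<k\le n}\frac{q_k^y}{q_k^x}\tag{4.2}$$
is $p$ times a product of some of the $q_{\delta_k}$ with $k\le n$. It is thus a polynomial, and $\|s_n\|_\infty\le L_n\|p\|_\infty$. This gives $rX_n^x\subset X_n^y$. By (a) we may pass to closures.

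(c) By (a) and (3.5), it suffices to treat $f\in\bigcup_nX_n^x$. Then $f-\Pi_N^xf$ is the finite sum $\sum_{n>N}u_n$, where
$$u_n=\Pi_n^xf-\pi_n^x\Pi_n^xf\in X_n^x.$$
By (3.1), (3.2), Lemma 5(c) and (3.5),
$$\begin{aligned}\|ru_n\|_{n,y}&=\|s_{n-1}Q_{n-1}^xu_n\|_{W_{n-1}^yv_n^y}\\&\le L_{n-1}^2\|p\|_\infty\|Q_{n-1}^xu_n\|_{dv_n^y}\le4\varepsilon_n\|p\|_\infty\|f\|_x.\end{aligned}$$
Since $ru_n\in X_n^y$, (3.4) gives $\|ru_n\|_y\le8\varepsilon_n\|p\|_\infty\|f\|_x$. Now sum over $n>N$. ∎

Suppose $y_j=x_j+1$ for all large $j$. Let $\mathcal R(x,y)$ be the set of all functions (4.1), where $p$ is any polynomial and $N$ is any stage after which $y$ follows $x$. By (4.2), a function of this form for one $N$ has the same form for every larger $N$. Hence $\mathcal R(x,y)$ is a vector space.

**Theorem 7.** *Suppose $y_j=x_j+1$ for all large $j$. For every nonzero $f\in X^x$, the set $\mathcal R(x,y)f$ is dense in $X^y$.*

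*Proof.* Normalize $\|f\|_x=1$. Since $\mathcal R(x,y)f$ is a vector space, it suffices to approximate $u=z^l/Q_k^y$ for fixed $k,l\ge0$.

Take $j$ large, let $n$ be the stage $(j,y_j)$, and write $L=L_{n-1}$. Then $n>k,l$, and $y$ follows $x$ after stage $n$. Stage $n$ is inactive for $x$ and active for $y$, and
$$Q_n^x=Q_{n-1}^x,\qquad\Pi_n^x=\Pi_{n-1}^x,\qquad Q_n^y=q_{\delta_n}Q_{n-1}^y,\qquad v_n^y=v_{\delta_n,\kappa_n}.$$

Put $g=Q_{n-1}^x\Pi_{n-1}^xf\in\mathcal A$. By (3.2) and (3.5), $\|g\|_d\le4L$. Since the sets $E_n$ increase to $\mathbb D$, (3.6) shows that for large $j$
$$L\,\|g1_{E_n}\|_d\ge\|(\Pi_{n-1}^xf)\,w_{n-1}^x1_{E_n}\|_{L^t}\ge1/2.$$
So $g\in\mathcal F(4L,E_n)$. Also $h=Q_{n-1}^yu$ belongs to $\mathcal H_n$. By choice 3 there is $p\in\mathcal P_n$ with
$$\Big\|\frac p{q_{\delta_n}}g-h\Big\|_{dv_n^y}<\frac{\varepsilon_n}L.$$

Let $r=pQ_n^x/Q_n^y\in\mathcal R(x,y)$. Then $r\Pi_n^xf-u\in X_n^y$, and
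$$Q_{n-1}^y\,(r\Pi_n^xf-u)=\frac p{q_{\delta_n}}g-h.$$
By (3.1), (3.2) and (3.4), $\|r\Pi_n^xf-u\|_y\le2\varepsilon_n$.

By Lemma 6(c) and choice 1 at stage $n+1$,
$$\|r(f-\Pi_n^xf)\|_y\le16\,\varepsilon_{n+1}\|p\|_\infty\le\frac{16}{n+1}.$$
Hence $\|rf-u\|_y\le2\varepsilon_n+16/(n+1)$, which tends to $0$ as $j\to\infty$. ∎

Taking $f=z-\lambda$ shows that $(z-\lambda)X^y$ is dense in $X^y$ for every $\lambda\in\mathbb C$. So these spaces have no bounded point evaluations, in contrast with those studied in [1] and [14].

## 5. The operator

Regard $\Omega$ as the compact group $\prod_j\mathbb Z/2^j\mathbb Z$. Its Haar measure $\mathbb P$ is the product of the uniform measures. Define a finite measure on $\Omega\times\mathbb D$ by
$$dm(x,z)=w^x(z)^t\,dA(z)\,d\mathbb P(x).$$
For $F\in L^t(m)$ write $F_x=F(x,\cdot)$, so that $\|F\|^t=\int\|F_x\|_x^t\,d\mathbb P(x)$. Put
$$\mathcal X=\{F\in L^t(m):F_x\in X^x\text{ for almost every }x\}.$$
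This subspace is closed, because a convergent sequence in $L^t(m)$ has a subsequence converging in almost every fibre. It is separable. It contains all bounded Borel functions of $x$, and it is invariant under multiplication by $\Phi(z)$ for $\Phi\in H^\infty(\mathbb D)$.

Let $\mathfrak B$ be the algebra of bounded operators on $L^t(m)$ that leave $\mathcal X$ invariant and commute with multiplication by every bounded Borel function of $z$.

**Theorem 8.** *For every nonzero $F\in\mathcal X$, the set $\mathfrak BF$ is dense in $\mathcal X$.*

*Proof.* **Step 1: operators in $\mathfrak B$.** Multiplication by $1_D(x)$ belongs to $\mathfrak B$ for each Borel set $D\subset\Omega$.

Let $\Sigma$ be the countable set of $\sigma\in\Omega$ with $\sigma_j=1$ for all large $j$. For $\sigma\in\Sigma$ and $N\ge1$, let $\Omega_{\sigma,N}$ be the Borel set of $x$ such that $x+\sigma$ follows $x$ after stage $N$. For a polynomial $p$ define
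$$(T_{\sigma,N,p}G)(x+\sigma,z)=1_{\Omega_{\sigma,N}}(x)\,p(z)\,\frac{Q_N^x(z)}{Q_N^{x+\sigma}(z)}\,G(x,z).$$
Translations preserve $\mathbb P$. So by Lemma 6(a), this operator is bounded on $L^t(m)$, with norm at most $L_N^2\|p\|_\infty$. It leaves $\mathcal X$ invariant by Lemma 6(b), and it commutes with multiplication by functions of $z$. Hence it belongs to $\mathfrak B$.

Enumerate as $T_1,T_2,\dots$ those $T_{\sigma,N,p}$ for which $p$ has coefficients in $\mathbb Q+i\mathbb Q$.

**Step 2: density in almost every fibre.** Since $\sum2^{-j}<\infty$, the Borel–Cantelli lemma shows that almost every $x$ satisfies $x_j\ne2^j-1$ for all large $j$. Choose a Borel set $\Omega_0$ of positive measure consisting of such points $x$ for which also $0\ne F_x\in X^x$.

The Borel set $\Omega_0+\Sigma$ has positive measure. Membership in it is unaffected by changing finitely many coordinates. By Kolmogorov's zero–one law, it has measure $1$.

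Let $y=x+\sigma$ with $x\in\Omega_0$ and $\sigma\in\Sigma$. Then $y_j=x_j+1$, as integers, for all large $j$. By Theorem 7, $\mathcal R(x,y)F_x$ is dense in $X^y$. By Lemma 6(a), it remains dense if we use only polynomials with coefficients in $\mathbb Q+i\mathbb Q$. Consequently,
$$\{(T_kF)_y:k\ge1\}\text{ is dense in }X^y\text{ for almost every }y.\tag{5.1}$$

**Step 3: patching.** Let $G\in\mathcal X$ and $\eta>0$. Let $D_k$ be the set of $y$ for which $k$ is the least index satisfying $\|(T_kF)_y-G_y\|_y<\eta$. With Borel representatives of $F$ and $G$, these sets are Borel by Tonelli's theorem. They are disjoint, and by (5.1) they cover almost all of $\Omega$.

The operator $T=\sum_{k\le K}1_{D_k}T_k$ belongs to $\mathfrak B$, and
$$\|TF-G\|^t\le\eta^t+\int_{\Omega\setminus(D_1\cup\dots\cup D_K)}\|G_y\|_y^t\,d\mathbb P(y).$$
The integral tends to $0$ as $K\to\infty$. ∎

**Corollary 9.** *Let $\Phi\in H^\infty(\mathbb D)$ be nonconstant, and let $S_\Phi$ be multiplication by $\Phi(z)$ on $\mathcal X$. Then $S_\Phi$ is a nonscalar $t$-subnormal operator without nontrivial hyperinvariant subspaces. Its spectrum is $\overline{\Phi(\mathbb D)}$.*

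*Proof.* The restrictions to $\mathcal X$ of operators in $\mathfrak B$ commute with $S_\Phi$. By Theorem 8, every nonzero hyperinvariant subspace equals $\mathcal X$.

If $\lambda\notin\overline{\Phi(\mathbb D)}$, then $1/(\Phi-\lambda)\in H^\infty(\mathbb D)$, so $S_\Phi-\lambda$ is invertible. Conversely, suppose $S_\Phi-\lambda$ has an inverse of norm $c$. Applying its powers to $1\in\mathcal X$ gives
$$\|(\Phi-\lambda)^{-k}\|_{L^t(m)}\le c^k\|1\|_{L^t(m)}\qquad(k\ge1).$$
This forces $|\Phi-\lambda|\ge1/c$ almost everywhere with respect to $m$. Since $w^x>0$, the inequality holds throughout $\mathbb D$, so $\lambda\notin\overline{\Phi(\mathbb D)}$.

The spectrum is thus $\overline{\Phi(\mathbb D)}$. In particular $S_\Phi$ is not scalar. ∎

**Proof of Theorem A.** Take $t=2$ and $H=\mathcal X$. Multiplication by $\Phi$ on $L^2(m)$ is normal, so $S_\Phi$ is subnormal.

To prove purity, consider
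$$H_0=\{F\in H:\bar\Phi^kF\in H\text{ for all }k\ge1\}.$$
This closed subspace is invariant under $\mathfrak B$, so it is $\{0\}$ or $H$. If $H_0=H$, then $S_\Phi$ is a nonscalar normal operator. By Fuglede's theorem it then has a nontrivial hyperinvariant subspace, contrary to Corollary 9. So $H_0=\{0\}$.

Now let $F$ lie in a reducing subspace on which $S_\Phi$ is normal. Then $\|S_\Phi^*F\|=\|S_\Phi F\|=\|\bar\Phi F\|$. Since $S_\Phi^*F$ is the orthogonal projection of $\bar\Phi F$ onto $H$, we get $\bar\Phi F=S_\Phi^*F$, which lies in the same reducing subspace. Iterating gives $F\in H_0$, so $F=0$. Thus $S_\Phi$ is pure.

Let $S=S_\Phi$ with $\Phi(z)=z$. By the Stone–Weierstrass theorem, the functions $g(x)z^l\bar z^k$ with $g\in C(\Omega)$ span a dense subspace of $L^2(m)$. So multiplication by $z$ on $L^2(m)$ is the minimal normal extension of $S$. Corollary 9 and Theorem 8 now give the first two assertions.

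For the last assertion, take $\Phi$ to be a universal covering map from $\mathbb D$ onto the given domain. ∎

## 6. Proof of Theorem B

Corollary 9 gives a counterexample for each $1\le t\le2$.

Let $2<t<\infty$, and let $t'<2$ be the conjugate exponent. We follow Brennan's method [2]. Suppose $S$ is multiplication by a bounded function $\Phi$ on a closed invariant subspace $X\subset L^t(m)$, and that $S$ is not scalar. Let $X^\perp\subset L^{t'}(m)$ be the annihilator of $X$ for the pairing $\int fg\,dm$. For $f\in X$ and $g\in X^\perp$, let $\nu_{f,g}$ be the image of the measure $fg\,m$ under $\Phi$.

**Case 1: some $\nu_{f,g}$ is nonzero.** Its Cauchy transform is then nonzero on a set of positive area. Since $t'<2$, Tonelli's theorem shows that $g/(\Phi-\lambda)\in L^{t'}(m)$ for almost every $\lambda$. So we can choose $\lambda$ with
$$\frac g{\Phi-\lambda}\in L^{t'}(m),\qquad\int\frac{fg}{\Phi-\lambda}\,dm\ne0.$$
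This function annihilates $(S-\lambda)X$ but not $f$. The closure of $(S-\lambda)X$ is therefore a proper subspace. It is hyperinvariant, and it is nonzero because $S$ is not scalar.

**Case 2: every $\nu_{f,g}$ is zero.** By the Hahn–Banach theorem, $X$ is invariant under multiplication by $1_E\circ\Phi$ for every Borel set $E\subset\mathbb C$.

Since $S$ is not scalar, some nonzero $f\in X$ is not an eigenvector. The image of $|f|^tm$ under $\Phi$ then has two distinct points $\lambda,\lambda'$ in its support. Put $s=|\lambda-\lambda'|/2$ and
$$Y=\{h\in X:h=0\text{ a.e. on }\{|\Phi-\lambda|>s\}\}=\Big\{h\in X:\sup_ks^{-k}\|(S-\lambda)^kh\|<\infty\Big\}.$$
The first description shows that $Y$ is closed, contains the nonzero function $f1_{\{|\Phi-\lambda|\le s\}}$, and does not contain $f$. The second shows that $Y$ is hyperinvariant. ∎
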